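\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof}\quad}
\newcommand{\qed}{\hfill$\Box$\vspace{0.2cm}}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}

\title{\bf Decompositions of complete multi-hypergraphs into tight cycles of varying lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k\geq3$, every large $n$ and every $\lambda$, we determine when the complete $k$-uniform hypergraph of order $n$ and multiplicity $\lambda$ decomposes into tight cycles of prescribed lengths between $k+2$ and $n$, with or without a factor of degree less than $k$. The case of Hamilton cycles proves a conjecture of Bailey and Stevens for large $n$.
\end{abstract}

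\section{Introduction}

The edges of a \emph{$k$-graph} are $k$-subsets of its vertex set, and $\lambda K_n^{(k)}$ is the $k$-graph on $n$ vertices in which each $k$-subset occurs as an edge $\lambda$ times. A \emph{decomposition} of a $k$-graph is a partition of its edges into subgraphs. For $m>k$, a \emph{tight $m$-cycle} consists of $m$ distinct vertices in a cyclic order, any $k$ consecutive vertices forming an edge. It has $m$ edges and is $k$-regular. Hence, if $\lambda K_n^{(k)}$ decomposes into tight cycles and an \emph{$r$-factor} (a spanning $r$-regular subgraph), then $r\equiv\lambda\binom{n-1}{k-1}\pmod k$, no cycle is longer than $n$, and the lengths sum to $\lambda\binom nk-\frac{rn}k$.

For $k=2$ and $r\in\{0,1\}$, Bryant, Horsley, Maenhaut and Smith \cite{BHMS} proved that these conditions are sufficient when all lengths are at least $3$, and found the further conditions needed when $2$-cycles are allowed. Their theorem builds on the solution of Alspach's problem, which is the case $\lambda=1$, by Bryant, Horsley and Pettersson \cite{BHP}. Here we extend it, for large orders, from graphs to every uniformity.

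\begin{theorem}\label{mainfull}
For each $k\geq3$ there is an $n_0$ such that the following holds for all integers $n\geq n_0$, $\lambda\geq1$, $0\leq r<k$ and $m_1,\ldots,m_t\geq k+2$. The $k$-graph $\lambda K_n^{(k)}$ can be decomposed into tight cycles of lengths $m_1,\ldots,m_t$ and an $r$-factor if and only if
\begin{itemize}
\item $\lambda\binom{n-1}{k-1}\equiv r\pmod k$;
\item $m_1,\ldots,m_t\leq n$; and
\item $m_1+\cdots+m_t=\lambda\binom nk-\frac{rn}{k}$.
\end{itemize}
\end{theorem}

A $0$-factor is empty, and $n_0$ does not depend on $\lambda$. Section \ref{secnec} deals with necessity, shows that $k+2$ cannot be replaced by $k+1$, and states a stronger theorem in which the factor is prescribed and may have large degree. That theorem is proved in Section \ref{secproof}. Unlike \cite{BHMS}, we do not treat small $n$, and we do not treat repeated edges as short cycles.

The case $\lambda=1$, $r=0$, $m_1=\cdots=m_t=n$ was conjectured by Bailey and Stevens \cite{BS}. Meszka and Rosa \cite{MR} constructed such decompositions for $k=3$ and small $n$. The strongest general results we know for long tight cycles are approximate. Bal and Frieze \cite{BF} covered almost all edges of quasirandom $k$-graphs by edge-disjoint tight Hamilton cycles, and Joos, K\"uhn and Sch\"ulke \cite{JKS} did so with prescribed cycle factors of large girth. For complete $k$-graphs we also make the latter result exact (Theorem \ref{factors}).

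When all the cycles have one fixed length, Theorem \ref{mainfull} belongs to the theory of designs developed by Keevash \cite{Kee} and by Glock, K\"uhn, Lo and Osthus \cite{GKLO}. For the much less restrictive Berge cycles, Hamilton decompositions were found by K\"uhn and Osthus \cite{KO}, and varying lengths were treated by Javadi, Khodadadpour and Omidi \cite{JKO}.

As in the solutions of the Oberwolfach problem \cite{GJKKO,KS}, our proof divides according to whether short cycles are plentiful. If they are, we finish with a theorem from \cite{GKLO}. If not, we reserve a sparse $k$-graph $X$ and prepare some long cycles whose vertices can be rearranged so that they use \emph{any} subgraph of $X$ having the correct vertex degrees. This construction draws on the transformers and nested vertex sets of iterative absorption \cite{BKLO,GKLO}, on the omni-absorbers of Delcourt and Postle \cite{DP}, and on Montgomery's use of sparse expanders as templates \cite{Mon}. Weighting paths and cycles by random walks follows Joos and K\"uhn \cite{JK}.

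From now on $k\geq3$ is fixed, $V$ is a set of $n$ vertices, and $K$ is the copy of $K_n^{(k)}$ on $V$. A $k$-graph is \emph{simple} if it has no repeated edge. We write $|H|$ for the number of edges of $H$, $\deg H\in\Z^V$ for its vector of vertex degrees, and $d_H(S)$ for the number of edges containing $S$. The maximum of $d_H(S)$ over $(k-1)$-sets is $\Delta(H)$. Sums and differences of $k$-graphs respect multiplicities. Tight paths are defined like tight cycles, with a linear order. For a list $M$, the sum of its entries is $\sum M$, the number of entries equal to $m$ is $\nu_m(M)$, and an \emph{$(M)$-decomposition} is a decomposition into tight cycles whose lengths are the entries of $M$.

Constants implied by $O(\cdot)$ depend only on $k$ and on any subscripts. The notation $o(\cdot)$ refers to $n\to\infty$ with all constants fixed. A $k$-graph is \emph{almost regular} if all its vertex degrees are $1+o(1)$ times their average.

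\section{Necessity and admissible lists}\label{secnec}

The count in the first paragraph proves that the conditions of Theorem \ref{mainfull} are necessary. Let $I$ be a simple $r$-regular $k$-graph on $V$, for any $r\geq0$. We call $M=(m_1,\ldots,m_t)$ \emph{$(\lambda,I)$-admissible} if
\begin{itemize}
\item[(A1)] $k+2\leq m_1,\ldots,m_t\leq n$;
\item[(A2)] $\lambda\binom{n-1}{k-1}\equiv r\pmod k$; and
\item[(A3)] $\sum M=\lambda\binom nk-|I|$.
\end{itemize}

\begin{theorem}\label{main}
There are $\xi>0$ and $n_0$, depending only on $k$, such that if $n\geq n_0$, $\Delta(I)\leq\xi n$ and $M$ is $(\lambda,I)$-admissible, then $\lambda K-I$ has an $(M)$-decomposition.
\end{theorem}

Since $n\binom{n-1}{k-1}=k\binom nk$, condition (A2) implies that $k$ divides $rn$. So Theorem \ref{mainfull} follows from Theorem \ref{main} and the next lemma.

\begin{lemma}\label{factor}
If $0\leq r<k<n$ and $k$ divides $rn$, then there is a simple $r$-regular $k$-graph $I$ on $V$ with $\Delta(I)\leq k$. If $k$ divides $n$, it is a union of $r$ perfect matchings.
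\end{lemma}

\proof Let $V=\Z_n$ and $d=\gcd(k,n)$, so that $rd/k$ is an integer less than $d$. Take the intervals of $k$ consecutive vertices whose first vertex lies in one of $rd/k$ chosen residue classes modulo $d$. Each class contributes $k/d$ to every degree.\qed

The lower bound in (A1) is best possible. Take $n\equiv1$ or $2\pmod{((k+1)!)^2}$ with $n\equiv k\pmod2$. Then $k$ divides $\binom{n-1}{k-1}$ and $k+1$ divides $\binom nk$. However, each $(k-1)$-set lies in an odd number $n-k+1$ of edges of $K$, and in $0$ or $2$ edges of a tight $(k+1)$-cycle. So $K$ has no decomposition into such cycles.

\section{Preliminary results}

A \emph{task} is a simple $k$-graph in which some vertices, the \emph{roots}, are identified with distinct vertices of $V$, and every other vertex is allotted a \emph{cell} $Q\subseteq V$. We require that every edge has a non-root vertex, that the cells of a task are pairwise equal or disjoint and avoid its roots, and that no cell $Q$ is allotted to more than $|Q|$ vertices. A \emph{placement} is an injection that fixes the roots and sends each other vertex into its cell. The \emph{root part} of an edge is its set of roots.

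Given some tasks and a collection of their edges, let $u(e)$ be the expected number of these edges sent to $e$ by uniformly random placements. For a $(k-1)$-set $S$, put $u(S,Q)=\sum_{v\in Q\setminus S}u(S\cup\{v\})$, and define $d_B(S,Q)$ in the same way by counting edges of a $k$-graph $B$. A list of subsets of $V$ is \emph{$\mu$-spread} if each set $T$ with $0\leq|T|<k$ is contained in at most $\mu n^{k-|T|}$ of its members. The edges of a $k$-graph $H$ are $(\Delta(H)/n)$-spread.

\begin{lemma}\label{spread}
If all cells have size at least $\delta n$, where $\delta$ is constant, and the root parts of a collection of edges are $\mu$-spread, then for this collection $u(S,V)=O(\mu\delta^{-k}n)$ for all $S$.
\end{lemma}

\proof For $T\subseteq S$, at most $\mu n^{k-|T|}$ edges have a root part meeting $S$ in $T$. The image of such an edge contains $S$ with probability $O((\delta n)^{-(k-1-|T|)})$. Sum over $T$.\qed

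The next proof uses the local lemma for random injections, due to Lu and Sz\'ekely \cite{LS}, and the bound on conditional probabilities from \cite{HSS}. We include both arguments.

\begin{lemma}\label{embed}
For each $C$ there is an $\e>0$ such that the following holds for each $\delta>0$ and all large $n$. Take at most $n^{k+1}$ tasks, each with vertex degrees at most $C$, at most $\e\delta n$ roots, and cells of size at least $\delta n$. Let $B\subseteq K$, and suppose that, with $u$ counting all edges of all tasks,
$$d_B(S,Q)+u(S,Q)\leq\e|Q|$$
for every $(k-1)$-set $S$ and every cell $Q$. Then the tasks have placements that are edge-disjoint from each other and from $B$, and whose union $H$ satisfies $\Delta(H)\leq4\max_Su(S,V)+\sqrt n$.
\end{lemma}

\proof We place the tasks in turn. Let $B'$ consist of $B$ and the edges used so far, and stop if $d_{B'}(S,Q)>5\e|Q|$ for some $S$ and some cell $Q$.

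Consider a uniformly random placement of the next task. An \emph{event} prescribes the images of the non-root vertices of one edge, and is \emph{bad} if it sends that edge into $B'$. Its probability is at most twice the product of the reciprocals of the relevant cell sizes. Two events are \emph{adjacent} if their domains or their images meet.

The bad events with a given vertex in their domain have total probability at most $10C\e$. Now fix a vertex $v$ of a cell $Q$. There are at most $C|Q|$ choices of an edge and a vertex of it that could be sent to $v$. If the edge has a second non-root vertex, the corresponding bad events have total probability at most $10\e/|Q|$. At most $C\e|Q|$ edges have no second non-root vertex, and each contributes at most $2/|Q|$. So, for small $\e$, the bad events adjacent to any event have total probability at most $1/4$.

Let $A$ be an event and $\mathcal S$ a set of bad events not adjacent to $A$. For any event $A'$ with the same domain, some cell-preserving permutation of $V$ takes $A$ to $A'$ and moves only vertices in their images. It maps the placements that satisfy $A$ and avoid $\mathcal S$ injectively to placements that satisfy $A'$ and avoid $\mathcal S$. Hence $\Pr(A\mid\overline{\mathcal S})\leq\Pr(A)$. For an arbitrary set $\mathcal S$ of bad events, separate those adjacent to $A$ from the others. Induction on $|\mathcal S|$ then gives $\Pr(\overline{\mathcal S})>0$ and
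$$\Pr(A\mid\overline{\mathcal S})\leq\frac{\Pr(A)}{1-2\cdot\frac14}=2\Pr(A).$$
We choose the placement uniformly among those with no bad event.

Fix $S$, and let $Q$ be a cell or $V$. Each task adds at most $C$ to $d_H(S,Q)$, and the conditional expectation of this increment is at most twice the contribution of the task to $u(S,Q)$. The exponential moment bound shows that $d_H(S,Q)$ exceeds $4u(S,Q)+\sqrt n$ with probability at most $e^{-\sqrt n/C}$. By a union bound, with positive probability this never happens, and then the process does not stop.\qed

We need two results from the literature. The first is the case $\delta=1/2$ of \cite[Theorem 1.2]{EGJ}.

\begin{lemma}\label{EGJ}{\rm (\cite{EGJ})}
Let $s\geq2$, $\kappa=1/(100s^2)$, and let $\Gamma$ be large. Let $\mathcal H$ be a simple $s$-graph with at most $\exp(\Gamma^{\kappa^2})$ edges, vertex degrees at most $\Gamma$, and at most $\Gamma^{1/2}$ edges through any pair. Take at most $\exp(\Gamma^{\kappa^2})$ nonnegative functions $\omega$ on its edges, each with $\omega(\mathcal H)\geq\Gamma^{3/2}\max\omega$. Then some matching $\mathcal M$ has $\omega(\mathcal M)=(1\pm\Gamma^{-\kappa})\omega(\mathcal H)/\Gamma$ for all these $\omega$.
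\end{lemma}

Here $\omega$ of a family means the sum of $\omega$ over its members. In a family of weighted sets, the \emph{load} of an element or pair is the total weight of the sets containing it.

\begin{lemma}\label{match}
Let $C$ and $0\leq p<1$ be constants. Let $\mathcal H$ be a family of at most $n^C$ sets, each of size between $2$ and $C$, with nonnegative weights $w$. Suppose that pairs have load at most $C/n$, elements have load at most $1+o(1)$, and the elements of a specified set $\Omega$ have load at most $1-p+o(1)$. Take at most $n^C$ test functions $\omega:\mathcal H\to[0,C]$, and let $R$ contain each element of $\Omega$ independently with probability $p$. With probability $1-o(1)$ there is a matching $\mathcal M\subseteq\mathcal H$ avoiding $R$ such that every test function satisfies
$$\omega(\mathcal M)=(1+o(1))\sum_{h\in\mathcal H}w(h)\omega(h)+o(n).$$
\end{lemma}

\proof Discard the sets meeting $R$, and divide the weight of each remaining set $h$ by $(1-p)^{|h\cap\Omega|}$. In expectation this preserves the sums $\sum w\omega$ and the loads outside $\Omega$, and divides the load of a surviving element of $\Omega$ by $1-p$. The effects of the individual random choices on a load are $O_{C,p}(1/n)$ and have bounded sum. Their effects on $\sum w\omega$ are bounded and have sum $O_{C,p}(\sum w\omega)$. By McDiarmid's inequality we may therefore assume that $p=0$.

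Now keep each set $h$ independently with probability $\sqrt n\,w(h)$. By Chernoff's bound, we may assume that degrees are at most some $\Gamma=(1+o(1))\sqrt n$, that pairs lie in at most $n^{1/5}$ sets, and that each $\omega$ has total $(1+o(1))\sqrt n\sum w\omega+o(n)$. Add private elements to make the sets distinct and of equal size. Add also $\lceil n^{4/5}\rceil$ isolated sets on which every $\omega$ equals $1$. Lemma \ref{EGJ} gives the result.\qed

A simple $k$-graph $H$ on $V$ is \emph{$(\eta,h,p)$-typical} if, for any $j\leq h$ distinct $(k-1)$-sets, $(1\pm\eta)p^jn$ vertices extend all of them to edges. Theorem 1.1 of \cite{GKLO} implies the following. For each simple $k$-graph $F$ and each $p\in(0,1]$ there are $\eta>0$ and $h$ such that every large $(\eta,h,p)$-typical $H$ decomposes into copies of $F$, provided that for $0\leq i<k$ the greatest common divisor of the degrees of $i$-sets in $F$ divides the degree of each $i$-set in $H$.

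\begin{lemma}\label{design}
For $\ell\geq k+2$ and $p\in(0,1]$ there are $\eta>0$ and $h$ such that every large $(\eta,h,p)$-typical $k$-graph, with size divisible by $\ell$ and vertex degrees divisible by $k$, decomposes into tight $\ell$-cycles.
\end{lemma}

\proof In the tight cycle $(1,2,\ldots,\ell)$, for $2\leq i<k$, the sets $\{1,\ldots,i\}$ and $\{1,\ldots,i-1,i+1\}$ lie in $k-i+1$ and $k-i$ edges respectively. The greatest common divisors are therefore $\ell,k,1,\ldots,1$.\qed

\section{A reduction of the problem}

We first remove the dependence on $\lambda$. A \emph{layer} is a regular $k$-graph $G=K-E^-+E^+$ with degree divisible by $k$, where $E^-$ and $E^+$ are simple. Its \emph{defect} is $\max(\Delta(E^-),\Delta(E^+))$. Note that $n$ divides $|G|$.

\begin{lemma}\label{layers}
Let $n$ be large and let $M$ be $(\lambda,I)$-admissible. Then $\lambda K-I$ is a sum of layers $G_1,\ldots,G_\lambda$ of defect at most $\max(\Delta(I),2\sqrt n)$, and $M$ can be partitioned into lists $M_1,\ldots,M_\lambda$ with $\sum M_j=|G_j|$.
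\end{lemma}

\proof Among any $n$ integers, some nonempty sublist has sum divisible by $n$. Since $n$ divides $\sum M$, we can partition $M$ into sublists whose sums are multiples of $n$ and at most $n^2$. Order these sublists. For $1\leq j\leq\lambda$, let $x_j$ be the first partial sum that is at least $j\binom nk-|I|$, and let $y_j=x_j-j\binom nk+|I|$. Then $0\leq y_j<n^2$, $y_\lambda=0$, and $ky_j/n$ is an integer.

Write $ky_j/n=ks+r$ with $0\leq r<k$. Then $s<n$ and $k$ divides $rn$. Take an $r$-factor from Lemma \ref{factor}, and add $s$ tight Hamilton cycles by Lemma \ref{embed}, for which $u(S,V)=O(1)$. This gives a simple regular $k$-graph $E_j$ with $y_j$ edges and $\Delta(E_j)\leq2\sqrt n$.

Put $E_0=I$, $x_0=0$ and $G_j=K-E_{j-1}+E_j$. Then $G_j$ is regular and has $x_j-x_{j-1}$ edges, a multiple of $n$, so it is a layer. Let $M_j$ consist of the sublists between $x_{j-1}$ and $x_j$.\qed

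\section{Proof of Theorem \ref{main}}\label{secproof}

The following two lemmas are proved in Sections \ref{secmany} and \ref{secfew}. Both concern a sequence of pairs $(G,M)$ with $n\to\infty$, in which $G$ is a layer of defect $o(n)$, the list $M$ satisfies (A1), and $\sum M=|G|$. We assume that
$$\gamma_m=\lim m\,\nu_m(M)\Big/\binom nk$$
exists for every $m$.

\begin{lemma}\label{many}
If $\gamma_\ell>0$ for some $\ell$, then $G$ has an $(M)$-decomposition for all large $n$.
\end{lemma}

\begin{lemma}\label{few}
If $\gamma_m=0$ for every $m$, then $G$ has an $(M)$-decomposition for all large $n$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{main}}\quad If the theorem fails, there is a sequence of counterexamples with $n\to\infty$ and $\Delta(I)=o(n)$. By Lemma \ref{layers}, each yields a layer $G$ of defect $o(n)$ and a list $M$ satisfying (A1), with $\sum M=|G|$, for which there is no $(M)$-decomposition. Pass to a subsequence on which every $\gamma_m$ exists. This contradicts Lemma \ref{many} or Lemma \ref{few}.\qed

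\section{Packing the long cycles}\label{seclong}

This section contains the steps common to both lemmas. Let $G=K-E^-+E^+$ and $M$ be as in Section \ref{secproof}, and put $G_0=K-E^-$. We choose constants
$$q,\qquad 1/\beta,\qquad D,\qquad g$$
in this order, each sufficiently large in terms of $k$ and the earlier ones, with $q$ a multiple of $k$.

\subsection{The reserve}

Label the vertices with elements of $\Z_q$, as evenly as possible. A sequence of $k$ labels is \emph{allowed} if it is constant or has sum $1$ or $2$. Let $X$ consist of the edges of $G_0$ whose labels are allowed. Then $\Delta(X)\leq3\lceil n/q\rceil$. No constant sequence has sum $1$ or $2$, so every vertex has degree $(2/q+q^{1-k}+o(1))\binom n{k-1}$ in $X$.

\begin{lemma}\label{filler}
There is an $h=h(k,q)$ such that, for any sequences $a$ and $b$ of $k-1$ labels, there is a sequence $f$ of between $k$ and $h$ labels with the following properties. Any $k$ consecutive terms of $afb$ are allowed, and $f$ contains $k-1$ consecutive copies of each label.
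\end{lemma}

\proof Extend $a$ to a block of $k$ labels with sum $1$. We may follow a block by a copy of itself, or by a copy in which one of the first $k-1$ labels is increased by $1$ and the last is decreased by $1$. All sums of $k$ consecutive terms are then $1$ or $2$. In a bounded number of such steps, the first $k-1$ labels of the block can be made arbitrary. In this way visit the $q$ constant sequences in turn, and then $b$.\qed

We call $f$ a \emph{connector}. Lengthening one of its constant runs of length at least $k-1$ keeps all sets of $k$ consecutive terms allowed.

A \emph{bundle} is a sublist $c$ of $M$ whose sum $|c|$ is at most $n$. To \emph{embed} $c$ on a set $V_c$ of size $|c|$ is to cover $V_c$ by vertex-disjoint tight cycles with the lengths in $c$. By repeated merging, any sublist can be partitioned into bundles of which at most one has sum at most $n/2$. To \emph{deal} a family of bundles, put $V$ in a cyclic order and give the bundles consecutive intervals $V_c$. If their total sum is divisible by $n$, all vertices lie in equally many $V_c$.

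\begin{lemma}\label{small}
If $M_0$ is a sublist of $M$ with $\sum M_0=o(n^k)$, then some $H_0\subseteq G_0-X$ with $\Delta(H_0)=o(n)$ has an $(M_0)$-decomposition. If $n$ divides $\sum M_0$, then $H_0$ can be chosen regular.
\end{lemma}

\proof Partition $M_0$ into bundles as above. If one has sum at most $n/2$, embed it first, by Lemma \ref{embed} with the single cell $V$. Deal the bundles so that this one receives the set it occupies. Each other bundle gives a task with no roots and the single cell $V_c$. These tasks have $o(n^k)$ edges in all, so Lemmas \ref{spread} and \ref{embed} place them, avoiding $E^-$, $X$ and the first bundle.\qed

\subsection{Paths and their completion}

A \emph{batch} is a family of at most $n$ bundles, each with sum greater than $n/2$ and all entries at least $g$, whose total sum is divisible by $n$. As in Lemma \ref{layers}, the entries of $M$ that are at least $g$ can be arranged into batches, apart from a sublist with sum at most $n^2$.

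Suppose that some batches are dealt using independent uniformly random orders, with a uniformly random starting vertex. Each $V_c$ is then a uniformly random set of its size. There are $O(n^{k-1})$ bundles and at most $n$ in each batch. So Hoeffding's inequality shows that
\begin{equation}\label{conc}
\begin{minipage}{0.85\textwidth}
a sum over the bundles $c$ of bounded quantities, each determined by the ordered interval $V_c$, is within $n^{k/2}\log n=o(n^{k-1})$ of its mean,
\end{minipage}
\end{equation}
except with probability smaller than any power of $1/n$.

For the rest of this section, let $\C$ be the set of bundles in some batches, and let $\beta/2\leq\beta'\leq2\beta$. Let $G'\subseteq G_0-X$ be almost regular, with $\Delta(K-G')\leq n/3$.

Choose an ordered edge of $G'$ uniformly, and repeatedly append a uniformly random vertex that forms an edge with the previous $k-1$ vertices. A sequence $P=(v_1,\ldots,v_s)$ in which any $k$ consecutive terms form an edge is obtained with probability
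\begin{equation}\label{walk}
\pi(P)=\frac1{k!\,|G'|}\prod_{i=2}^{s-k+1}\frac1{d_{G'}(\{v_i,\ldots,v_{i+k-2}\})}=O_s(n^{-s}).
\end{equation}
Summing over the end vertices shows that any $k$ consecutive terms form a uniformly random ordered edge. Hence each term equals a given vertex with probability $(1+o(1))/n$. A vertex is repeated with probability $O_s(1/n)$, even after conditioning on one term or one edge.

Suppose each $V_c$ is partitioned into sets $N_c$ and $F_c$. A \emph{segment} is a pair $(c,P)$, where $P$ is an ordered tight path of $G'$ with $D$ vertices, all in $N_c$. We regard it as the set consisting of the edges of $P$ and the pairs $(c,v)$ with $v\in P$.

\begin{lemma}\label{weights}
There are sets $V_c=N_c\cup F_c$ for $c\in\C$, with $|V_c|=|c|$ and $|N_c|=\lfloor(1-\beta')|c|\rfloor$, and weights on the segments, such that the following hold with $\sigma=\sum_c|N_c|$.
\begin{itemize}
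\item[{\rm(i)}] All vertices lie in equally many sets $V_c$.
\item[{\rm(ii)}] Each $k$-set lies in $\sum_c(\beta'|c|/n)^k+o(n^{k-1})$ of the sets $F_c$, and each $F_c$ has $(1+o(1))\beta'|c|/q$ vertices of each label.
\item[{\rm(iii)}] Each $(c,v)$ with $v\in N_c$ has load $1+o(1)$, and pairs have load $O_D(1/n)$.
\item[{\rm(iv)}] For $e\in G'$ and $1\leq i\leq D-k+1$, the segments whose $i$th edge is $e$ have total weight $\sigma/(D|G'|)+o(1)$.
\end{itemize}
\end{lemma}

\proof Deal the batches at random, and let $N_c$ be the initial part of the interval $V_c$. Then (i) holds, and (ii) follows from (\ref{conc}) and the hypergeometric tail bound. Put $\alpha_c=|N_c|/n$, and give $(c,P)$ the weight $\frac nD\alpha_c^{1-D}\pi(P)$.

The paths through $v$ have total probability $(1+o(1))D/n$. Given that $v\in N_c$, the expected proportion of this total that lies in $N_c$ is $\alpha_c^{D-1}+o(1)$. Exchanging one vertex of $N_c$ changes the amount lying in $N_c$ by $O_D(n^{-2})$. The bounded differences inequality for random subsets gives the first part of (iii). The second part follows from (\ref{walk}), since two different edges span at least $k+1$ vertices.

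By (\ref{conc}), for every $P$ the weights of the segments $(c,P)$ sum to $\pi(P)(\sigma/D+o(n^k))$. This gives (iv).\qed

Call a set of pairwise disjoint segments \emph{good} if
\begin{itemize}
\item[(G1)] the set $J_c$ of vertices of $N_c$ not on a path of $c$ has size $o(n)$ for every $c$, and each vertex lies in $o(n^{k-1})$ of the sets $J_c$; and
\item[(G2)] the first and last edges of the paths are $O(1/D)$-spread.
\end{itemize}
Whenever we apply Lemma \ref{match} to a family containing these weighted segments, we may assume that the chosen segments form a good set. For (G1), use (iii) and the test functions that indicate the segments of a given bundle, or the segments through a given vertex. For (G2), use (iv) and the functions that count the first and last edges containing a given $(k-1)$-set.

\begin{lemma}\label{complete}
Take a good set of segments and a $k$-graph $H$ on $V$ with $\Delta(H)=O(n/D)$. Suppose that $H$ is empty or that $\sum_{c\in\C}|c|\geq\frac12\binom nk$. Then every $c\in\C$ can be embedded on $V_c$ so that the sum of all the cycles equals the sum of the paths, $H$, and a subgraph of $X$.
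\end{lemma}

\proof First assign each edge of $H$ to a bundle $c$ for which $F_c$ contains it, so that each bundle receives at most $n/\sqrt D$ edges and these are vertex-disjoint. This can be done greedily. By Lemma \ref{weights}(ii), an edge has at least $\beta^kn^{k-1}/O(1)$ candidate bundles. Of these, $O(n^{k-1}/D)$ already hold an edge meeting it, and $O(n^{k-1}/\sqrt D)$ are full.

The paths and assigned edges of $c$ are its \emph{pieces}, and the other vertices of $V_c$ are \emph{free}. There are $O(n/\sqrt D)$ pieces and $O(\beta n)$ free vertices. With $\delta=\beta/(10q)$, at least $\delta n$ free vertices have any given label.

Distribute the pieces among the cycles of $c$, leaving room for $h$ further vertices after each piece, with $h$ as in Lemma \ref{filler}. If some piece did not fit, the total spare room would be at most $(n/g)(D+h)$. But it is at least $q\delta n-O(hn/\sqrt D)$, which is larger.

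In each cycle, join the label sequences of consecutive pieces by connectors. For a cycle with no piece, use a cyclic sequence $af$, where $f$ is a connector from some $a$ to itself. These steps prescribe labels for fewer than $\delta n$ free positions. Now lengthen constant runs until every cycle has its required length and each label is used at exactly as many free positions as there are free vertices with that label. This is possible because every cycle has a run of every label, and the two totals to be made up are equal.

We obtain a task whose edges are the edges of these cycles that contain a free position. Its roots are the first and last $k-1$ vertices of the pieces, and its cells are the sets of free vertices with a given label. Every placement completes an embedding of $c$ on $V_c$, using edges with allowed labels.

It remains to apply Lemma \ref{embed} with $B=E^-$. Each nonempty root part lies in the first or last edge of a piece, so these root parts are $O(1/D)$-spread. By Lemma \ref{spread}, their edges contribute $O(\delta^{-k}n/D)$ to $u(S,V)$. An edge without roots in the task of $c$ is sent to a given $e$ with probability $O((\delta n)^{-k})$, and only if $e\subseteq F_c\cup J_c$. By Lemma \ref{weights}(ii) and (G1), there are $O(\beta^kn^{k-1})$ such $c$. So these edges contribute $O(\beta^{k+1}\delta^{-k})=O(\beta q^k)$ to $u(e)$. The hypotheses of Lemma \ref{embed} follow from the choice of $\beta$ and $D$.\qed

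\section{The case of many short cycles}\label{secmany}

\noindent{\bf Proof of Lemma \ref{many}}\quad Choose the constants of Section \ref{seclong} with $q$ large in terms of $\ell$ and $\gamma_\ell$, and with $g>\ell$. Write $\nu_m=\nu_m(M)$, and let $\Lambda$ be the set of lengths $m<g$ with $m\neq\ell$ and $\nu_m\geq n^2$. Arrange the entries that are at least $g$ into batches as in Section \ref{seclong}, and let $\C$ be the set of their bundles. The entries outside these batches and outside $\Lambda\cup\{\ell\}$ have sum $o(n^k)$. Pack them by Lemma \ref{small}.

Next, cover each edge of $E^+$ by its own tight $\ell$-cycle, using the vertices of that edge as roots and the rest of $V$ as the cell. The root parts are $o(1)$-spread. So Lemmas \ref{spread} and \ref{embed} place the other edges of these cycles on unused edges of $G_0-X$, and they form a $k$-graph with $\Delta=o(n)$.

Let $G'$ be what remains of $G_0-X$. It is almost regular, and $\Delta(K-G')=O(n/q)$. Take the weighted segments of Lemma \ref{weights}, with $\beta'=\beta$.

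For $m\in\Lambda$, let $\mathcal P_m$ be the set of sequences $(v_1,\ldots,v_m)$ that form tight cycles in $G'$. All $k-1$ edges that close the cycle contain $v_m$. Hence, given its first edge, the random sequence in (\ref{walk}) lies in $\mathcal P_m$ with probability $1-O(1/q)$. The product in (\ref{walk}) includes all but $k$ of the $m$ sets of $k-1$ cyclically consecutive vertices. So rotating a member of $\mathcal P_m$ changes $\pi$ by a factor $1+O(1/q)$. It follows that the members of $\mathcal P_m$ containing any given edge have total probability $(1+O(1/q))m/|G'|$. The implied constants do not depend on $m$.

Regard $P\in\mathcal P_m$ as its set of edges, and give it weight $(1+q^{-1/2})\nu_m\pi(P)$. Together with the segments, these sets put load $1-\gamma_\ell+O(q^{-1/2})$ on every edge of $G'$, and load $O_g(1/n)$ on every pair. Apply Lemma \ref{match} with $\Omega=G'$ and $p=\gamma_\ell-q^{-1/3}$. As further test functions, use the indicator of each $\mathcal P_m$ and the number of edges containing each $(k-1)$-set.

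We obtain a good set of segments and, for each $m\in\Lambda$, between $\nu_m$ and $(1+2q^{-1/2})\nu_m$ tight $m$-cycles. All are edge-disjoint and avoid the random set $R$. Each $(k-1)$-set lies in $O(q^{-1/3}n)$ unused edges of $G'-R$. Discard a uniformly random set of surplus cycles of each length, keeping exactly $\nu_m$. By the hypergeometric tail bound, the last estimate remains true with probability $1-o(1)$. Now embed the bundles of $\C$ by Lemma \ref{complete}, with $H$ empty.

The unused edges of $G$ form a simple $k$-graph $G''\supseteq R$ with $\Delta(G''-R)=O(q^{-1/3}n)$. Since $R$ is a random subset of $G'$, Chernoff's bound and the choice of $q$ allow us to assume that $G''$ is $(\eta,h,\gamma_\ell)$-typical, for the $\eta$ and $h$ of Lemma \ref{design}. We have removed only tight cycles, so the vertex degrees of $G''$ are divisible by $k$. Its size is $\ell$ times the number of $\ell$-cycles still required. Lemma \ref{design} completes the decomposition.\qed

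\section{The case of few short cycles}\label{secfew}

\subsection{Exchanges of bounded size}

A \emph{frame} is a sequence of $2k-2$ distinct vertices with a gap in the middle, and its two halves are its \emph{sides}. A \emph{unit} consists of some vertex-disjoint frames and equally many further vertices, called \emph{loose}. A \emph{filling} of the unit puts one loose vertex into each gap, and so produces vertex-disjoint tight paths with $k$ edges each. All fillings have the same vertex set and the same sides. A family of units \emph{fills} a $k$-graph if the units have fillings whose edge sets partition it.

\begin{lemma}\label{basic}
Let $R$ and $U$ be disjoint sets of sizes $k-2$ and $s$, and let $y_1,\ldots,y_s$ be vertices outside $R\cup U$, not necessarily distinct. Using new vertices, one can construct $s$ units and a simple $k$-graph $A$ such that the units fill
$$A+\{R\cup\{u_j,y_j\}:1\leq j\leq s\}$$
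for every ordering $u_1,\ldots,u_s$ of $U$. Each edge of $A$ has a new vertex, and its old vertices lie in $R\cup\{u\}$ for some $u\in U$.
\end{lemma}

\proof Order $R$. Take a sequence $a$ of $k-1$ new vertices, and $s-1$ disjoint frames on further new vertices. The $j$th unit has these $s-1$ frames, the frame with sides $a$ and $(R,y_j)$, and the loose set $U$.

Given an ordering of $U$, put $u_j$ into the last-mentioned frame of unit $j$, and put $u_{j+i}$ into its $i$th common frame, with subscripts modulo $s$. Over all the units, each common frame receives every vertex of $U$ once. The first $k-1$ edges of the path $(a,u_j,R,y_j)$ depend only on $u_j$, and each contains a vertex of $a$. Its last edge is $R\cup\{u_j,y_j\}$. So the edges other than these last edges form a fixed $k$-graph $A$, as required.\qed

We say that these units \emph{supply} the edges $R\cup\{u_j,y_j\}$.

\begin{lemma}\label{node}
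Let $T_1,\ldots,T_d$ be simple $k$-graphs with the same degree vector. Using new vertices, one can construct a simple $k$-graph $A$ and a family of units that fills $A+T_i$ for every $i$. Each edge of $A$ has a new vertex, and its old vertices, if any, lie in a single edge of some $T_i$. The size of the construction is bounded in terms of $k$, $d$ and $|T_1|$.
\end{lemma}

\proof By adding the same disjoint edges on new vertices to every $T_i$, and later counting them as part of $A$, we may assume that the $T_i$ have a common size $s\geq d$. We refer to the filling of $A+T_i$ as \emph{state $i$}.

Take a new $(k-2)$-set $R$ and new vertices $a_j,b_j$ for $j\in\Z_s$. The $k$-graphs $Z_i=\{R\cup\{a_j,b_{i+j}\}:j\in\Z_s\}$, for $1\leq i\leq d$, are edge-disjoint and have the same degree vector. Lemma \ref{basic} gives units that supply $Z_i$ in state $i$.

For each $i$, pair the edges of $T_i$ with those of $Z_i$. Join each pair $e,e'$ by a \emph{chain} $e=e_0,e_1,\ldots,e_{k+1}=e'$, formed as follows. Replace one vertex of $e$ by a new vertex private to the chain. Replace the other vertices, one at a time, by vertices of $e'$. Finally replace the private vertex.

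Each \emph{step} of a chain has the form $S\cup\{x\},S\cup\{y\}$. In state $i$, \emph{select} the first edge and the vertex $x$ in each step of a chain belonging to $i$, and select the second edge and $y$ in all other steps. The selected edges, together with $Z_i$, comprise $T_i$, all inner edges of all chains, and $Z_1,\ldots,Z_d$, each edge occurring once. The multiset of selected vertices is the multiset of all the vertices $y$, plus $\deg T_i-\deg Z_i$. It is therefore independent of $i$.

It remains to supply the selected edges, together with a fixed set of other edges. Take a new $(k-2)$-set $R'$. For each step take a new vertex $u$, and form sets
$$S=S_0,\ S_1,\ \ldots,\ S_{k-1}=R'\cup\{u\}$$
by replacing one vertex at a time, introducing $u$ first. For $1\leq j<k$, apply Lemma \ref{basic} to the set $S_{j-1}\cap S_j$, the loose set $\{x,y\}$, and the two vertices in which $S_{j-1}$ and $S_j$ differ. Let these units supply $S_{j-1}$ with the selected vertex, and $S_j$ with the other one of $x,y$.

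Apply Lemma \ref{basic} once more, to $R'$, the set of all the vertices $u$, and the fixed multiset of selected vertices. In each state, these units can supply $S_{k-1}$ with the selected vertex, for all steps at once. Thus for each step we supply exactly the selected edge and the edges $S_j\cup\{x\}$ and $S_j\cup\{y\}$ for $1\leq j<k$.

Let $A$ consist of these last edges, the inner edges of the chains, the $Z_i$, the edges added at the start, and the fixed $k$-graphs from Lemma \ref{basic}. Every application of that lemma uses its own new vertices. Together with the private vertices of the chains and steps, this ensures that no edge is repeated. An edge of $A$ has old vertices only if it arises from a chain, and then they lie in the first edge of that chain.\qed

\subsection{Exchanging subgraphs of the reserve}

Put $\mu=q^{-1/2}$. We identify a multiset of vertices with its vector in $\Z^V$. A \emph{type} is either a multiset of size $k$ or a vector $v-v'$ with $v\neq v'$. Let $[\tau]$ denote the generator corresponding to the type $\tau$ in the free abelian group on the types. A \emph{relation} is a list of at most $2k$ \emph{terms} $\pm[\tau]$ for which the vectors $\pm\tau$ sum to zero. We also use a relation to denote the sum of its terms in the free group.

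\begin{lemma}\label{relations}
There is a list of relations, including for each $e\in X$ a separate relation $\rho_e$ with a distinguished term $+[e]$, that has the following properties.
\begin{itemize}
\item[{\rm(i)}] Each vertex is in the support of $O(\mu n^{k-1})$ terms.
\item[{\rm(ii)}] If $z:X\to\{0,\pm1\}$ and $\sum_ez(e)e=0$ in $\Z^V$, then there are coefficients $x_\rho\in\{0,\pm1\}$ with $x_{\rho_e}=z(e)$ and $\sum_\rho x_\rho\rho=\sum_ez(e)[e]$.
\end{itemize}
\end{lemma}

\proof Let $V=U_0=\{0,\ldots,n-1\}$ and $b=\lceil\sqrt q\rceil$. For $j\geq1$, let $U_j$ be the set of multiples of $2^{j-1}b$ in $V$, stopping at the first $J$ with $U_J=\{0\}$. Let $\varphi_j:U_j\to U_{j+1}$ round down. Give each multiset $f$ of size $k$ on $U_j$ a capacity $c_j(f)$. Let $c_0$ be the indicator of $X$. For $j\geq1$, let $c_j(f)=k|U_j|^{k-1}$ if $f=kv$ for some vertex $v$, and $c_j(f)=k$ otherwise.

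For each $j<J$ and each $f$ on $U_j$, take $c_j(f)$ copies of
\begin{equation}\label{project}
[f]-[\varphi_j(f)]-\sum_{v\in f}[v-\varphi_j(v)],
\end{equation}
omitting terms whose vector is zero. Those with $j=0$ are the relations $\rho_e$. For each $f$ on $U_{j+1}$ that is not of the form $kv$, take $\sum_{f':\varphi_j(f')=f}c_j(f')$ copies of
\begin{equation}\label{reduce}
k[f]-\sum_{v\in f}[kv],
\end{equation}
where $k[f]$ stands for $k$ terms. Sums over $v\in f$ respect multiplicity.

The multisets containing a given vertex have total capacity $O(n^{k-1}/q)$ at level $0$, and $O(|U_j|^{k-1})$ at level $j\geq1$. The fibres of $\varphi_0$ have size at most $b$, and those of the other maps have size at most $2$. So each vertex occurs in $O(bn^{k-1}/q+(n/b)^{k-1}+\log n)$ terms, which proves (i).

For (ii), start with $z_0=\sum z(e)[e]$. Suppose that $z_j$ is an integer combination of multisets on $U_j$, with vector sum zero and with $|z_j(f)|\leq c_j(f)$. Subtract $z_j(f)$ times (\ref{project}) for every $f$. The total coefficient of $[v-\varphi_j(v)]$ is the $v$-coordinate of the vector sum of $z_j$, and so is zero. What remains is the image of $z_j$ under $\varphi_j$.

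Now use (\ref{reduce}) to bring the coefficient of every multiset not of the form $kv$ below $k$ in absolute value. There are enough copies to do so. Call the result $z_{j+1}$. Its vector sum is zero, so its $v$-coordinate gives $k|z_{j+1}(kv)|\leq k^2|U_{j+1}|^{k-1}$. Thus $z_{j+1}$ respects the capacities. Finally, $U_J$ carries only one multiset, so $z_J=0$.\qed

We use the standard fact (see \cite{HLW}) that on any number of vertices there is a multigraph, with degrees bounded by an absolute constant, in which each cut has at least as many edges as there are vertices on its smaller side. Replace each edge by two opposite arcs. By the max-flow min-cut theorem, any demands in $\{0,\pm1\}$ with sum zero are then the net inflows of a flow with values in $\{0,1\}$.

\begin{lemma}\label{exchange}
Let $Y_0\subseteq X\subseteq B\subseteq K$ with $\Delta(B)\leq4n/q$. There are a $k$-graph $A\subseteq K-B$ with $\Delta(A)=O(\mu n)$ and a family of units on $V$, each with $O(1)$ vertices, such that
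\begin{itemize}
\item[{\rm(i)}] each vertex lies in $O(\mu n^{k-1})$ units, and the sides of all frames of all units are $O(\mu)$-spread; and
\item[{\rm(ii)}] the units fill $A+Y$ for every $Y\subseteq X$ with $\deg Y=\deg Y_0$.
\end{itemize}
\end{lemma}

\proof Take the relations of Lemma \ref{relations}. For each type $\tau$, put a directed expander as above on the set of undistinguished terms of that type, and say that its arcs have type $\tau$. Contract the terms of each relation to a single \emph{node}, and delete loops. Each node meets $O(1)$ arcs.

Give each arc of type $\tau$ two $k$-graphs $W^+$ and $W^-$ with $\deg W^+-\deg W^-=\tau$, as follows. If $\tau=v-v'$, take a new $(k-1)$-set $S$ and let $W^+=\{S\cup\{v\}\}$ and $W^-=\{S\cup\{v'\}\}$. If $\tau=v_1+\cdots+v_k$, take disjoint new $(k-1)$-sets $S_1,\ldots,S_k$, let $W^+=\{S_i\cup\{v_i\}:1\leq i\leq k\}$, and let $W^-$ partition $\bigcup S_i$ into $k-1$ edges.

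Treat $W^++W^-$ as a task rooted at the support of $\tau$, with the rest of $V$ as its cell. Each edge has at most one root, so the root parts are $O(\mu)$-spread by Lemma \ref{relations}(i). Lemmas \ref{spread} and \ref{embed} place all these tasks edge-disjointly in $K-B$, with union $W$ satisfying $\Delta(W)=O(\mu n)$.

A \emph{choice} at a node is a $k$-graph consisting of one of $W^+,W^-$ for each arc at the node, and possibly the edge $e$ if the node is $\rho_e$. The \emph{default} choice takes $W^-$ for incoming arcs and $W^+$ for outgoing arcs, and takes $e$ exactly when $e\in Y_0$. Apply Lemma \ref{node} at each node to all the choices with the same degree vector as the default.

The resulting fixed $k$-graphs are tasks of size $O(1)$, rooted at their old vertices. Each root part lies in an edge of $W+X$ belonging to the node, and each such edge belongs to at most two nodes. So the root parts are $O(\mu)$-spread, and we can place these tasks avoiding $B+W$. Let $A$ be the sum of $W$ and their images. Then $\Delta(A)=O(\mu n)$. Every vertex of a unit, and every side of a frame, lies in an edge of $A+X$ belonging to its node. This gives (i).

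Now let $Y$ be as in (ii), and apply Lemma \ref{relations}(ii) to the difference $z$ of the indicators of $Y$ and $Y_0$. Give each undistinguished term $\pm[\tau]$ of $\rho$ the demand $\pm x_\rho$. For each type these demands sum to zero, so they are met by a flow with values in $\{0,1\}$. On each arc with flow $1$, exchange the default roles of $W^+$ and $W^-$. At $\rho_e$, take $e$ exactly when $e\in Y$.

At a node $\rho$, the exchanges alter the degree vector by $x_\rho$ times the vector sum of the undistinguished terms. This is $-z(e)e$ if $\rho=\rho_e$, and zero otherwise. In the first case it is cancelled by the change at $e$. So every node has a choice with the default degree vector, and these choices partition $W+Y$. The units therefore fill $A+Y$.\qed

\subsection{Completing the decomposition}

\noindent{\bf Proof of Lemma \ref{few}}\quad Let $\theta>0$ be small in terms of $k$, and choose the constants of Section \ref{seclong} with $q$ large in terms of $\theta$. The entries less than $g$ have sum $o(n^k)$. Hence $M$ can be partitioned into batches and a list $M_0$ with $\sum M_0=o(n^k)$. Since $n$ divides $\sum M$, it divides $\sum M_0$. Take a regular $H_0$ from Lemma \ref{small}.

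By random sampling, choose an almost regular $X'\subseteq X$ with $(\beta+o(1))\binom nk$ edges. Apply Lemma \ref{exchange} with $Y_0=X-X'$ and $B=X+E^-+H_0$ to obtain $A$ and the units.

Set aside batches containing $\theta n^{k-1}+O(n)$ bundles, call these bundles \emph{hosts}, and deal them at random. By (\ref{conc}), we may assume that the vertex set of each unit lies in at least $\theta n^{k-1}/O(1)$ of the host sets $V_c$. Assign each unit greedily to such a host, so that each host receives at most $\sqrt\mu\,n$ units and these are vertex-disjoint. This is possible since, by Lemma \ref{exchange}(i), only $O(\sqrt\mu\,n^{k-1})$ hosts are excluded at any stage.

Lay out the frames assigned to a host along its cycles, with one position for each gap and at least $k$ other positions after each frame. There is room because the cycles have length at least $g$. The edges not containing a gap form a task. Its roots are the vertices of the frames, and its single cell is the part of $V_c$ outside the assigned units. Each root part lies in a side of a frame, and there are $O(\theta n^k)$ edges in all. So the root parts are $O(\theta)$-spread. Lemmas \ref{spread} and \ref{embed} place these tasks avoiding $B+A$, with union $H_1$ satisfying $\Delta(H_1)=O(\theta n)$.

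Any fillings of the units complete these placements to embeddings of the hosts. Thus
\begin{equation}\label{hosts}
\begin{minipage}{0.85\textwidth}
whenever $Y\subseteq X$ and $\deg Y=\deg Y_0$, the $k$-graph $H_1+A+Y$ decomposes into embeddings of the hosts on their sets $V_c$.
\end{minipage}
\end{equation}
In particular, $H_1+A+Y_0$ is regular.

Let $\C$ be the set of remaining bundles, and let $G'=G_0-X-H_0-H_1-A$. Then
$$G'+E^++X'=G-H_0-(H_1+A+Y_0)$$
is regular and has $\sum_{c\in\C}|c|$ edges. It follows that $G'$ is almost regular. Also $\Delta(K-G')=O(\theta n)$.

Apply Lemma \ref{weights} with $\beta'=|X'|/\sum_{c\in\C}|c|$, so that $\sigma=(1+o(1))|G'|$. Every edge of $G'$ has load $1-(k-1)/D+o(1)$. Apply Lemma \ref{match} with $p=0$, including the test functions that count the edges containing each $(k-1)$-set. We obtain a good set of segments for which the unused edges of $G'$, together with $E^+$, form a $k$-graph $H$ with $\Delta(H)=O(n/D)$.

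By Lemma \ref{complete}, the bundles of $\C$ have embeddings with sum $G'+E^++X''$ for some $X''\subseteq X$. This sum is regular by Lemma \ref{weights}(i), and it has the same size as $G'+E^++X'$. Hence $\deg X''=\deg X'$, and $Y=X-X''$ satisfies $\deg Y=\deg Y_0$. Apart from $H_0$, the edges of $G$ not yet used are those of $H_1+A+Y$, and (\ref{hosts}) completes the $(M)$-decomposition.\qed

In this last proof, $g$ depends only on $k$ and each bundle in a batch is embedded as a union of vertex-disjoint cycles. We may take $G=K$ and prescribe bundles of sum $n$, each forming a batch on its own. This gives the following.

\begin{theorem}\label{factors}
For each $k\geq3$ there is a $g$ such that the following holds for all large $n$ with $k\mid\binom{n-1}{k-1}$. Take any $\frac1n\binom nk$ $k$-graphs of order $n$, each a vertex-disjoint union of tight cycles of lengths at least $g$. Then $K_n^{(k)}$ decomposes into one copy of each.
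\end{theorem}

\end{document}
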